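# The dimension of the varieties of Lie, associative and commutative algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all sufficiently large $n$ we determine the exact dimension and the largest irreducible components of the varieties of $n$-dimensional Lie, associative and commutative algebras. Previously only the leading term of the dimension was known. The variety of Lie algebras has a unique largest component, and its general member is solvable but not nilpotent. We also find the exact dimension of the Hilbert scheme of $n$ points in $\mathbb A^D$ for $D\ge(\frac12+\eta)n$ and $n$ large. The proof combines Sims's counting method with the eigenspace dimension count that Reichstein and Vonessen used for generic stabilizers.

## 1. Introduction

Let $k$ be an algebraically closed field and $E=k^n$. A *law* is a bilinear map $E\times E\to E$. The Lie laws, the associative laws and the commutative associative laws form affine varieties $\mathrm{Lie}_n$, $\mathrm{Ass}_n$ and $\mathrm{Com}_n$. Let $\mathrm{Nil}_n\subset \mathrm{Lie}_n$ consist of the nilpotent laws. Let $\mathrm{Ass}^1_n$ and $\mathrm{Com}^1_n$ be the open sets of laws with an identity element. **In the Lie case we assume $\operatorname{char}k=0$.** In the other cases the characteristic is arbitrary.

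Finding the dimensions and generic points of these varieties is a classical problem [Ve, Ga, KN, Sh, Po].

### Previous results

Adapting Sims's enumeration of $p$-groups [Si], Neretin [Ne] proved that
$$\dim \mathrm{Lie}_n=\tfrac2{27}n^3+O(n^{8/3}),\quad \dim \mathrm{Com}_n=\tfrac2{27}n^3+O(n^{8/3}),\quad \dim \mathrm{Ass}_n=\tfrac4{27}n^3+O(n^{8/3}).$$
Poonen [Po] proved the corresponding estimate for $\mathrm{Com}^1_n$, gave an explicit lower bound, and applied these results to Hilbert schemes. For the enumeration of finite groups and rings, the exponent $8/3$ was lowered to $5/2$ by Newman and Seeley (see [BNV]) and by Blackburn and McLean [BM]. To my knowledge, even the order of the second term of these dimensions was unknown.

Recently Su and Xia [SX] and Li and Qiao [LQ] proved that almost all groups of order $p^n$ have class two. Li and Qiao also announce analogous counts of rings of order $p^n$ for fixed $p$. These results count isomorphism classes of finite objects and do not give the dimensions above. We do not use them.

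### New results

Consider the following familiar families.

* $\mathcal C_{d,w}$, for $d+w=n$, consists of the laws of the given kind that admit a $w$-dimensional subspace $W$ with $EE\subseteq W$ and $EW=WE=0$.
* $\mathcal U_{d,w}$, for $d+w=n-1$, consists of the laws isomorphic to an algebra of $\mathcal C_{d,w}$ with an identity adjoined.
* $\mathcal L_{d,w}$, for $d+w=n-1$, consists of the Lie laws with an element $x$ such that $\operatorname{ad}x$ is diagonalizable, with eigenvalues $0,1,2$ of multiplicities $1,d,w$. Thus $E=kx\oplus V\oplus W$, and the rest of the law is an arbitrary map $\Lambda^2V\to W$.

**Theorem 1.** *There is an absolute constant $n_0$ such that the following holds for $n\ge n_0$. In each row of the table put $d=\lfloor 2r/3\rfloor$ and $w=\lceil r/3\rceil$.*

| Variety | $r$ | Dimension $M$ | Family |
|---|---|---|---|
| $\mathrm{Lie}_n$ | $n-1$ | $\frac12d(d+3)w+n$ | $\mathcal L_{d,w}$ |
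| $\mathrm{Com}_n$ | $n$ | $\frac12d(d+3)w$ | $\mathcal C_{d,w}$ |
| $\mathrm{Com}^1_n$ | $n-1$ | $\frac12d(d+3)w+2n-1$ | $\mathcal U_{d,w}$ |
| $\mathrm{Nil}_n$ | $n$ | $\frac12d(d+1)w$ | $\mathcal C_{d,w}$ |
| $\mathrm{Ass}_n$ | $n$ | $d(d+1)w$ | $\mathcal C_{d,w}$ |
| $\mathrm{Ass}^1_n$ | $n-1$ | $d(d+1)w+2n-1$ | $\mathcal U_{d,w}$ |

1. *The variety has dimension $M$.*
2. *The closure of the listed family is the only component of dimension $M$, except in the last three rows when $r\equiv1\pmod 3$. In that case there is exactly one more, with indices $(d+1,w-1)$.*
3. *Every component of dimension greater than $M-n^2/5$ is the closure of a family of the listed series, for some indices.*

For example, $\dim\mathrm{Lie}_{3l+1}=l^3+(l+1)^3$ for large $l$. The third row says that Poonen's lower bound is eventually exact. In contrast with the results for groups, the typical Lie law is not nilpotent.

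**Theorem 2.** *Let $\eta>0$, let $n\ge n_0(\eta)$, and let $D\ge(\frac12+\eta)n$. Put $d=\min\{D,\lfloor 2(n-1)/3\rfloor\}$. Then*
$$\dim \operatorname{Hilb}^n(\mathbb A^D)=Dn-(n-1)^2+\tfrac12d(d+3)(n-1-d).$$
*There is exactly one component of this dimension. Its general point is a local scheme with Hilbert function $(1,d,n-1-d)$.*

Some lower bound on $n$ is necessary: $\dim \mathrm{Lie}_3=6$, while the formula gives $5$. We do not compute $n_0$.

### Method

Reichstein and Vonessen [RV, §§4–5] show as follows that a generic point of a Grassmannian has trivial stabilizer in $G=\mathrm{PGL}_n$. A nontrivial stabilizer would contain a semisimple element $g\neq1$. The fixed points of $g$ split along its eigenspaces, and their translates fill a set of dimension at most
$$\dim G-\dim C_G(g)+\dim \operatorname{Fix}(g).$$
An estimate in terms of the largest eigenspace shows that this is too small, apart from one exceptional case.

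We carry out this argument on varieties of laws. In [RV] the semisimple element is obtained using a division algebra. Here structure theory supplies a weight decomposition or a Peirce decomposition (§5). The eigenspace count (§6) shows that the only nontrivial decomposition that matters is the one defining $\mathcal L_{d,w}$.

The count requires a linear space of tensors in place of the variety of laws. Sections 3 and 4 provide this. Lemmas 3.1(a) and 3.2 and Proposition 3.3(a) are versions of Sims's arguments, reproved in the form we need. The use of annihilators in Propositions 3.3(b) and 4.1 is related to the use of centralizers in [LQ].

## 2. Conventions and the three families

In the Lie, commutative and associative cases respectively, put
$$N(d)=\tbinom d2,\ \tbinom{d+1}2,\ d^2\qquad\text{and}\qquad \kappa=\tfrac12,\ \tfrac12,\ 1.$$
Thus $N(d)=\kappa d^2+O(d)$. Define
$$f(d,w)=(N(d)+d)\,w\ \ge\ \kappa d^2w,\qquad F(r)=\max_{d+w=r}f(d,w).$$

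Implied constants are absolute. All sets of laws whose dimension we estimate are constructible, and parameter counts are applications of the fibre dimension theorem. Finitely many discrete choices do not affect dimension. We say that certain data *determine* a product if any two laws under consideration with the same data have the same value of that product.

**Lemma 2.1.**

(a) *The three families are irreducible. We have $\dim\mathcal C_{d,w}\le f(d,w)$, with equality if $w\le N(d)$. Moreover*
$$\dim\mathcal U_{d,w}=\dim\mathcal C_{d,w}+2n-1,\qquad \dim\mathcal L_{d,w}=\tfrac12d(d+3)w+n.$$

(b) *For $r\ge2$, the sequence $f(d,r-d)$ increases strictly up to $d=\lfloor2r/3\rfloor$ and then decreases strictly. The only exception is a tie between this $d$ and $d+1$ in the Lie and associative cases when $r\equiv1\pmod3$.*

(c) *In the Lie case, $\mathcal C_{d+1,w}\subseteq\overline{\mathcal L_{d,w}}$.*

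*Proof.* (a) The family $\mathcal C_{d,w}$ is the image of a vector bundle of rank $N(d)w$ over the Grassmannian of subspaces $W$. If $w\le N(d)$, a general law recovers $W$ as $EE$.

A law in $\mathcal U_{d,w}$ is uniquely given by its identity element, its radical (a complementary hyperplane), and the law on the radical.

For $\mathcal L_{d,w}$, the choices of $x$, $V$, $W$ and $\Lambda^2V\to W$ form an irreducible variety of dimension
$$n+d(w+1)+w(d+1)+\tbinom d2w.$$
For a given law, the admissible elements are exactly those of $x+(V\oplus W)$, and each determines its eigenspaces. So the fibres have dimension $n-1=d+w$.

(b) With $w=r-d$, the difference $f(d+1,w-1)-f(d,w)$ equals $\frac12(d+2)(2r-3d-3)+1$ in the commutative case. It equals $\kappa(d+1)(2r-3d-2)$ in the other two cases.

(c) We use a deformation of the kind studied in [GO]. Write a law in $\mathcal C_{d+1,w}$ on $kx\oplus V\oplus W$. Let $\Delta$ be the derivation of the ideal $V\oplus W$ that is $1$ on $V$ and $2$ on $W$. Let $x$ act on this ideal by $\operatorname{ad}x+\lambda\Delta$ instead of $\operatorname{ad}x$. For $\lambda\ne0$, the element $x/\lambda$ acts by $2$ on $W$ and by $1$ on $(V\oplus W)/W$. So the new law lies in $\mathcal L_{d,w}$. At $\lambda=0$ we recover the original law. ∎

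## 3. Nilpotent laws: a coarse bound

In §§3–4 all products are written by juxtaposition. We use the identities
$$x(yz)=(xy)z\quad\text{(associative)},\qquad x(yz)=(xy)z+y(xz)\quad\text{(Lie)}.\tag{3.1}$$

Let $A$ be a nilpotent algebra of dimension $n$, and let $A^j$ be the span of the products of $j$ elements. For a subspace $X$ put
$$Z_X=\{y\in A^2: Xy=yX=0\},\qquad Z=Z_A.$$
Define
$$d=\dim A/A^2,\quad m=\dim A^2,\quad w=\dim A^2/A^3,\quad t=\dim A^2/Z.$$
Then $t=0$ if and only if $A^3=0$. Let $s$ be the least dimension of a subspace $U$ with $UU+A^3=A^2$. Clearly $s\le d$.

**Lemma 3.1.**

(a) *If $XX+A^3=A^2$, then $A^2$ is spanned by monomials of length at least two in elements of $X$.*

(b) *The left multiplications by elements of $X$ determine all monomials in $X$ and the left multiplications by them. The same holds on the right.*

(c) *Fix a basis of a complement $V$ to $A^2$. Some $X$ spanned by at most $t$ basis vectors has $Z_X=Z$. For each $j\le\min(t,d)$, some $X$ spanned by $j$ basis vectors has $\dim Z_X\le m-j$.*

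*Proof.* (a) Let $X^j$ be the span of the monomials of length $j$. Since $AX\subseteq X^2+A^3$, identity (3.1) gives $AX^j\subseteq X^{j+1}+A^{j+2}$. By induction, $A^j=X^j+A^{j+1}$ for $j\ge2$. Now use nilpotency.

(b) The multiplication operators satisfy $L_{xy}=L_xL_y$ and $R_{xy}=R_yR_x$ in the associative case. They satisfy $L_{xy}=[L_x,L_y]$ and $R_x=-L_x$ in the Lie case.

(c) The space $V$ generates $A$, so these formulas give $Z_V=Z$. Hence, as long as $Z_X\ne Z$, adjoining a suitable basis vector to $X$ makes $Z_X$ smaller. ∎

In the next lemma we regard multiplication as a bilinear map from $\bar V=A/A^2$ to $\bar W=A^2/A^3$. For $B\subseteq \bar V$, write $B^2\subseteq \bar W$ for the span of the products of its elements.

**Lemma 3.2.** *Every subspace $B\subseteq \bar V$ satisfies $\dim B^2\le w-s+\dim B+1$. In particular $s\le w+1$. If $s\geq1$, there are independent $x_1,\dots,x_s\in\bar V$ such that the spaces $U_i=\langle x_1,\dots,x_i\rangle$ satisfy*
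$$U_1^2\subsetneq U_2^2\subsetneq\dots\subsetneq U_s^2=\bar W.$$

*Proof.* Let $g_i$ be the maximum of $\dim(B+\langle v_1,\dots,v_i\rangle)^2$. It is attained on a dense open set of tuples.

Suppose $g_{i+1}=g_i$ with $i\ge1$. Take a tuple attaining $g_i$ and put $B'=B+\langle v_1,\dots,v_{i-1}\rangle$. The set $\Omega$ of vectors $u$ with $\dim(B'+ku)^2=g_i$ is open and nonempty. For $u,v\in\Omega$ we have
$$(B'+ku)^2=(B'+ku+kv)^2=(B'+kv)^2.$$
This space is therefore independent of $u$, and it contains $uv$ for all $u,v\in\Omega$. Since $\Omega$ spans $\bar V$, it equals $\bar W$.

Thus $g_1,g_2,\dots$ increases strictly until it reaches $w$. So $g_i=w$ for $i=w-\dim B^2+1$, and $s\le\dim B+i$. For the last assertion, take $B=0$ and a general $s$-tuple. ∎

**Proposition 3.3.** *Let $\mathcal X$ be the set of nilpotent laws on $k^n$ with given $d,w,s,t$.*

(a) *We have $\dim\mathcal X\le\Phi+O(n^{8/3})$, where*
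$$\Phi=\begin{cases}\frac12(m-s)(d^2+sm)&\text{in the Lie and commutative cases,}\\ d^2(m-s)+\frac12sm^2&\text{in the associative case.}\end{cases}$$

(b) *For $0\le j\le\min(t,d)$, we have $\dim\mathcal X\le\kappa d^2m-\kappa j(d-j)^2+O((s+1)n^2)$.*

*Proof.* (a) Put $u=m-w$. At a cost of $n^2$ parameters, we may assume that the standard basis $x_1,\dots,x_d,y_1,\dots,y_m$ has these properties:

* the $y_l$ span $A^2$, and each higher power of $A$ is spanned by a final segment of them;
* $x_1,\dots,x_s$ lift the vectors of Lemma 3.2;
* for $l<s$ we have $y_l=x_ax_b$ for some $a,b\le l+1$.

We fix these finitely many pairs $(a,b)$.

First we count the products $x_ix_j$. Divide the $x_i$ into $O(n^{1/3})$ blocks of size at most $n^{2/3}$. By Lemma 3.2, the products within the union of two blocks lie, modulo $A^3$, in a subspace of dimension at most $w-s+2n^{2/3}+1$. Choosing all these subspaces costs $O(n^{8/3})$ parameters. Including their components in $A^3$, the products $x_ix_j$ therefore cost at most
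$$\kappa d^2(m-s)+O(n^{8/3}).$$

Next, $x_iy_l$ lies in the span of the $y_{l'}$ with $l'>\max(l,w)$. So the products $x_iy_l$ with $i\le s$ cost at most $s(wu+u^2/2)\le sm^2/2$.

By Lemma 3.1(a),(b), these data determine left multiplication by every element of $A^2$. In the Lie and commutative cases this determines the law. It does so in the associative case as well, since $A^2$ is spanned by monomials $x_ay$ with $a\le s$, and $x_i(x_ay)=(x_ix_a)y$. This proves the associative bound.

In the other two cases, the products $x_iy_l$ with $l+1<i\le s$ may be omitted. Indeed $y_l=x_ax_b$ with $a,b<i$, and
$$x_iy_l=x_a(x_ix_b)\quad\text{(commutative)},\qquad x_iy_l=x_a(x_ix_b)-x_b(x_ix_a)\quad\text{(Lie)}.$$
So they are recovered by induction on $i$. This saves $s^2u/2-O(n^2)$ parameters. Since $w\ge s-1$,
$$s\left(wu+\tfrac12u^2-\tfrac12su\right)=\tfrac12s\bigl(m(m-s)-w(w-s)\bigr)\le\tfrac12sm(m-s)+O(n^2).$$
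This proves (a).

(b) At a cost of $O(n^2)$ parameters, fix the space $A^2$, a complement $V=X\oplus V'$, and an $s$-dimensional $U$ with $UU+A^3=A^2$. By Lemma 3.1(c) we may take $\dim X=j$ and $\dim Z_X\le m-j$.

The products with a factor in $U$ cost at most $2sn^2$ parameters. They determine all products with a factor in $A^2$, and hence $Z_X$. The products in $V$ with a factor in $X$ cost at most $(N(d)-N(d-j))m$.

Now (3.1) determines $x(vv')$ and $(vv')x$ for all $x\in X$ and $v,v'\in V'$. So $vv'$ is determined modulo $Z_X$, and the remaining products cost at most $N(d-j)(m-j)$. Adding these costs gives (b). ∎

**Corollary 3.4.** *Let $\mathcal X$ be the set of nilpotent laws on $k^n$ with given $d$ and $t$.*

(a) *If $d\le n/2$, then $\dim\mathcal X\le\kappa n^3/8+O(n^{8/3})$.*

(b) *If $d\ge n/2$, then $\dim\mathcal X\le\kappa d^2m+O(n^{8/3})$.*

(c) *For each $0<\varepsilon<1/4$ there is $c>0$ such that $\dim\mathcal X\le\kappa d^2m-cn^3$ whenever $d\ge n/2$, $t\ge\varepsilon n$ and $n$ is large.*

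*Proof.* Since $s\le m+1$, replacing $s$ by $\min(s,m)$ changes $\Phi$ by $O(n^2)$. So we may assume $s\le\min(d,m)$ when estimating $\Phi$.

(a) Rescale so that $d+m=1$. Then $0\le s\le d\le\frac12$. In the associative case $\Phi$ is affine in $s$. Its value at $s=0$ is $d^2m\le\frac18$, and its value at $s=d$ is $(d-3d^3)/2\le\frac19$. In the other cases put $h=m-d\ge0$. Expanding gives
$$\tfrac18-2\Phi=d\left(s-\tfrac h2\right)^2+hs(d-s)+2h\left(s-\tfrac14\right)^2\ge0.$$

(b) If $d\ge m\ge s$, then in all three cases
$$\Phi\le\kappa d^2m-\tfrac12s^2m.\tag{3.2}$$

(c) Choose $\gamma>0$ small in terms of $\varepsilon$. For $s\le\gamma n$, apply Proposition 3.3(b) with $j=\lfloor\varepsilon n\rfloor$, noting that $d-j\ge n/4$. For $s>\gamma n$, apply (3.2) and $m\ge t\ge\varepsilon n$. ∎

## 4. Nilpotent laws: reduction to a linear space

Fix vector spaces $Z\subseteq Y\subseteq R$ with $\dim R\le n$ and $\dim Y/Z=t$. Let $\mathcal N$ be the set of nilpotent laws on $R$ with $R^2=Y$ and $Z_R=Z$. Let $\mathcal T$ be the vector space of bilinear maps $R/Y\times R/Y\to Z$ that are alternating, symmetric or arbitrary, according to the case. We regard its elements as laws on $R$.

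**Proposition 4.1.** *For every linear space $\mathcal B$ of bilinear maps $R\times R\to R$,*
$$\dim(\mathcal N\cap\mathcal B)\le\dim(\mathcal T\cap\mathcal B)+22t^2n.$$

The point is that the error is $O(t^2n)$, which is negligible compared with $tn^2$ when $t=o(n)$.

*Proof.* Fix a complement $V$ to $Y$ and a basis of $V$. For each law in $\mathcal N$ there is a space $X$, spanned by at most $3t$ basis vectors, such that
$$XX+R^3+Z=Y\qquad\text{and}\qquad Z_X=Z.$$
The first condition needs at most $2t$ vectors, because products of basis vectors span $Y/(R^3+Z)$. The second needs at most $t$, by Lemma 3.1(c). There are finitely many choices of $X$, so we fix one. By Lemma 3.1(a), applied to $R/Z$, the space $Y$ is spanned by $Z$ and the monomials of length at least two in $X$.

Put $H=X\oplus Y$, and record the following data.

1. The products $H\times H\to Y$. They factor through $H/Z$, which has dimension at most $4t$. So they cost at most $16t^2n$ parameters.
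2. The products $V\times X\to Y/Z$ and $X\times V\to Y/Z$. They cost at most $6t^2n$ parameters.

It suffices to show that two laws with the same record differ by an element of $\mathcal T$.

The record determines every monomial $y$ in $X$. Let $v\in V$. If $y$ has length one, then $vy$ and $yv$ are determined modulo $Z$. If $y=y'y''$, then
$$vy=(vy')y'',\quad yv=y'(y''v)\qquad\text{or}\qquad vy=-yv=(vy')y''+y'(vy''),$$
in the associative and Lie cases respectively. By induction, the inner products are elements of $Y$ determined modulo $Z$. The outer products are then determined exactly, by item 1. Hence all products with a factor in $Y$ are determined.

For $v,v'\in V$ and $x\in X$, identity (3.1) and item 2 now determine $x(vv')$ and $(vv')x$. So $vv'$ is determined modulo $Z_X=Z$.

The difference of two laws with the same record thus takes values in $Z$ and vanishes when either argument is in $Y$. It therefore lies in $\mathcal T$. ∎

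## 5. The grading attached to a law

By a *grading* of a vector space $R$ we mean a decomposition $R=\bigoplus_{i\in I}R_i$ into nonzero subspaces, together with a partially defined product $*$ on $I$ such that

$$\text{in an equation } i*j=l,\ \text{any two of } i,j,l \text{ determine the third.}\tag{5.1}$$

A law $\nu$ on $R$ is *graded* if $\nu(R_i,R_j)\subseteq R_{i*j}$. The right side is read as $0$ when $i*j$ is undefined.

To each law $\mu$ of one of our three kinds we attach a decomposition $E=S\oplus R$, a grading of $R$, and a graded nilpotent law $\nu$ on $R$ of the same kind.

### Associative and commutative laws

Let $R$ be the radical, and let $S$ be a semisimple complement, given by the Wedderburn–Malcev theorem. Put $\nu=\mu|_R$.

Adjoin a new identity to the algebra. Then $S^+=k1\oplus S$ is a product of matrix algebras. Let $e_0,e_1,\dots$ be its diagonal matrix units. Grade $R$ by the nonzero Peirce spaces $R_{(i,j)}=e_iRe_j$. Put $(i,j)*(j,l)=(i,l)$ whenever all three indices occur.

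### Lie laws

We use the nilshadow construction of Auslander and Green [AG], chosen compatibly with a Levi factor. The structure theory used here is in [Ja, Chapters II–III].

Let $R$ be the solvable radical, $S$ a Levi subalgebra, and $\mathfrak n$ the nilradical of $R$. Then $[E,R]\subseteq\mathfrak n$. Let $\mathfrak c$ be a Cartan subalgebra of the centralizer $R^S$. Since $R=R^S+[S,R]$ and $R^S=\mathfrak c+[R^S,R^S]$, we have $R=\mathfrak c+\mathfrak n$.

Decompose $R=\bigoplus_\alpha R^\alpha$ into generalized weight spaces for $\mathfrak c$. These spaces are $S$-stable, and $R^\alpha\subseteq\mathfrak n$ for $\alpha\ne0$. Each weight is linear and vanishes on $\mathfrak c\cap\mathfrak n$. Extend it to $R$ by zero on $\mathfrak n$.

For $x\in R$, let $\sigma(x)$ act on $R^\alpha$ by the scalar $\alpha(x)$. The $\sigma(x)$ are commuting derivations of $R$ with image in $\mathfrak n$. Define
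$$\nu(x,y)=\mu(x,y)-\sigma(x)y+\sigma(y)x\qquad(x,y\in R).\tag{5.2}$$
This map takes values in $\mathfrak n\subseteq\ker\sigma$. So the elements $x-\sigma(x)$ form a subalgebra of the solvable Lie algebra $\sigma(R)\ltimes R$, and $\nu$ is its law. The element $x-\sigma(x)$ is ad-nilpotent for $x\in\mathfrak n$ and for $x\in\mathfrak c$. In a solvable Lie algebra the ad-nilpotent elements form a subspace. Hence $\nu$ is a nilpotent Lie law.

The operators $\sigma(x)$ and $\operatorname{ad}y$, for $y\in S$, are derivations of $\mu|_R$. They commute with $\sigma(R)$ and have image in $\ker\sigma$. So they are derivations of $\nu$ as well.

Choose a Cartan subalgebra $\mathfrak h$ of $S$, and let $R_{(\chi,\alpha)}$ be the $\chi$-weight space of $\mathfrak h$ in $R^\alpha$. The nonzero spaces among these form a grading, with $*$ given by addition of weights. The law $\nu$ is graded.

Finally, $\sigma$ vanishes on $\nu(R,R)$ and on every piece of nonzero weight. Therefore
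$$\text{if }\sigma\ne0,\text{ then the weight }0\text{ occurs in }R/\nu(R,R).\tag{5.3}$$

### Skeletons

In every case put $Y=\nu(R,R)$, and let $Z$ be the set of elements of $Y$ that annihilate $R$ on both sides under $\nu$. Both spaces are graded and $S$-stable. Indeed, they are ideals of $(E,\mu)$ in the associative case, and they are stable under derivations of $\nu$ in the Lie case.

The *skeleton* $\tau$ of $\mu$ consists of:

* the decomposition $E=S\oplus R$;
* all products with a factor in $S$;
* the grading of $R$, with $I$ regarded as an abstract finite set with a partial product;
* the flag $Z\subseteq Y\subseteq R$.

**For each $n$ there are only finitely many skeletons up to $\mathrm{GL}(E)$.** There are finitely many semisimple algebras $S$ of dimension at most $n$. Their modules or bimodules of dimension at most $n$ are completely reducible and fall into finitely many isomorphism classes. The same therefore holds for such modules equipped with a decomposition into submodules and a compatible flag. There are also finitely many tables for $*$.

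Fix a skeleton $\tau$. Let $\mathcal N_\tau$ and $\mathcal T_\tau$ be the sets of graded elements in the sets $\mathcal N$ and $\mathcal T$ of §4. Let $\mathcal F_\tau$ be the set of bilinear maps on $E$ that have the prescribed products with a factor in $S$, and whose restriction to $R$ is:

* an element $\nu\in\mathcal N_\tau$, in the associative and commutative cases;
* of the form $\nu(x,y)+\sigma(x)y-\sigma(y)x$ in the Lie case, where $\nu\in\mathcal N_\tau$ and $\sigma(x)$ acts on each $R_i$ by an arbitrary linear form in $x$.

Put $\mathcal X_\tau=\mathrm{GL}(E)\cdot\mathcal F_\tau$. Finitely many of these sets cover all laws of the given kind.

Let $G_\tau\subseteq \mathrm{GL}(E)$ be the stabilizer of the skeleton. It preserves $\mathcal F_\tau$. So every fibre of $\mathrm{GL}(E)\times\mathcal F_\tau\to\mathcal X_\tau$ contains a copy of $G_\tau$. As in [RV, §5], we obtain
$$\dim\mathcal X_\tau\le n^2-\dim G_\tau+\dim\mathcal N_\tau+|I|\,n.\tag{5.4}$$

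## 6. The eigenspace count

For a skeleton $\tau$ put
$$q=\dim S,\qquad d=\dim R/Y,\qquad t=\dim Y/Z,\qquad z=\dim Z.$$
Let $d_i$ and $z_i$ be the dimensions of the graded pieces of $R/Y$ and $Z$. Choose $a$ with $d_a$ maximal and $b$ with $z_b$ maximal. Define
$$e=(d-d_a)+(z-z_b),\qquad \delta=n-d_a-z_b=q+t+e.$$

Call $\tau$ *large* if $\dim\mathcal X_\tau\ge\frac{4\kappa}{27}n^3-n^2$. Since $F(r)\ge\frac{4\kappa}{27}r^3-O(r)$, for large $n$ every other skeleton satisfies
$$\dim\mathcal X_\tau\le F(n-1)-n^2/5\le F(n)-n^2/5.\tag{6.1}$$
All $o(\cdot)$ terms below are uniform over large skeletons as $n\to\infty$.

**Lemma 6.1.** *For a large skeleton and large $n$,*
$$d_a=(\tfrac23+o(1))n,\qquad z_b=(\tfrac13+o(1))n,\qquad \delta=o(n),\qquad a*a=b,$$
*and $\dim\mathcal N_\tau\le N(d_a)z_b+O(\delta^2n)$.*

*Proof.* By (5.4), $\dim\mathcal N_\tau\ge\frac{4\kappa}{27}n^3-O(n^2)$. Apply Corollary 3.4 in dimension $n-q$. We have $\frac18<\frac4{27}$, and on $[0,1]$ the function $x^2(1-x)$ attains its maximum $\frac4{27}$ only at $x=\frac23$. So parts (a) and (b) give $q=o(n)$ and $d=(\frac23+o(1))n$. Part (c) then gives $t=o(n)$. Hence $z=(\frac13+o(1))n$.

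Proposition 4.1 now gives $\dim\mathcal T_\tau\ge\kappa d^2z-o(n^3)$. On the other hand, a graded tensor splits along the graded pieces, so
$$\dim\mathcal T_\tau=\kappa\Sigma+O(n^2),\qquad\text{where }\ \Sigma=\sum_{i*j=l}d_id_jz_l.$$
By (5.1), $\Sigma\le d^2z_b$ and $\Sigma\le d\,d_a\,z$. Thus $e=o(n)$.

If $(a,a,b)$ did not occur among the triples $(i,j,l)$ in the sum, we would have $\Sigma=O(en^2)=o(n^3)$, a contradiction. So $a*a=b$.

By (5.1) again, every other triple differs from $(a,a,b)$ in at least two positions. These triples contribute at most $3e^2n$. Hence $\dim\mathcal T_\tau\le N(d_a)z_b+3e^2n$, and Proposition 4.1 gives the last assertion. ∎

Put $\theta=1$ if $a=b$, and $\theta=2$ otherwise.

**Lemma 6.2.** *For a large skeleton and large $n$,*
$$n^2-\dim G_\tau\le\theta\,d_az_b+O(\delta n).$$
*In the associative and commutative cases $\theta=1$.*

*Proof.* In the associative and commutative cases, $a*a=b$ forces $a=b=(i,i)$ for some $i$. Suppose $e_i$ lay in a matrix factor of $S^+$ of size at least two. Then another Peirce piece of $R/Y$ would also have dimension $d_a$, contradicting $d_a>d/2$. So $e_i$ spans a one-dimensional factor of $S^+$.

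Thus $S$ acts on $R_a$ by scalars on both sides, and it preserves the sum of the other pieces. Therefore $G_\tau$ contains the stabilizer in $\mathrm{GL}(R_a)$ of the flag $Z\cap R_a\subseteq Y\cap R_a$. This gives
$$\dim G_\tau\ge d_a^2+d_az_b+z_b^2.$$

In the Lie case write $a=(\chi,\alpha)$. Weight multiplicities are invariant under the Weyl group of $S$, and $d_a>d/2$. Hence $\chi=0$ and $b=(0,2\alpha)$.

In a nontrivial irreducible $S$-module $P$, the zero weight space is the sum of the images of the spaces $P_\gamma$ under root vectors of weight $-\gamma$, where $\gamma$ runs over the roots. Its dimension is thus at most the total dimension of the nonzero weight spaces. It follows that the $S$-invariants have codimension at most $e$ in $(R/Y)_a$, and likewise in $Z\cap R_b$.

The decomposition $R=R^S\oplus[S,R]$ is compatible with the grading and with the flag. So, for $c\in\{a,b\}$, the group $G_\tau$ contains the stabilizer of the induced flag in $\mathrm{GL}(R_c\cap R^S)$. Hence
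$$\dim G_\tau\ge(d_a-e)^2+(z_b-e)^2+(2-\theta)(d_a-e)(z_b-e).$$

In all cases the lemma follows from $n=d_a+z_b+\delta$ and $e\le\delta$. ∎

### Proof of Theorem 1

Let $\tau$ be large. We have $|I|\le\delta+2$. So (5.4) and the two lemmas give
$$\dim\mathcal X_\tau\le f(d_a,z_b)+(\theta-1)d_az_b+O((\delta^2+1)n).\tag{6.2}$$
Here $N(d_a)\ge(\frac29-o(1))n^2$ and $d_az_b=(\frac29+o(1))n^2$. For $\delta\ge1$ the error term is $o(\delta n^2)$.

**The case $\delta\ge\theta$.** We have
$$f(d_a,z_b)\le f(d_a,z_b+\delta)-\delta N(d_a)\le F(n)-\delta N(d_a).$$
Since $\delta\le2(\delta-\theta+1)$, inequality (6.2) gives, for large $n$,
$$\dim\mathcal X_\tau\le F(n)-(\delta-\theta+1)\left(\tfrac29-o(1)\right)n^2\le F(n)-n^2/5.\tag{6.3}$$

In the remaining two cases we identify the laws $\mu$ with skeleton $\tau$.

**The case $\delta=0$.** Here $S=0$ and $t=0$, so $\nu\in\mathcal C_{d,z}$. In the Lie case, suppose $\sigma\ne0$. Then (5.3) gives $a=0$, so $b=0$ and $R=R_0$. This means $\sigma=0$, a contradiction. So in every case $\mu=\nu\in\mathcal C_{d,z}$.

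**The case $\delta=1$, $\theta=2$.** This is the Lie case, with $a\ne0$ and $b=2a$. Since $\dim S\le1$, we have $S=0$, and hence $\sigma\ne0$. By (5.3) and a dimension count,
$$E=R_0\oplus R_a\oplus R_{2a},\qquad R_0=kx,\qquad Y=Z=R_{2a}.$$
The nonzero linear form $a$ vanishes on $R_a\oplus R_{2a}$, so we may assume $a(x)=1$. Also $\nu(x,R_a)\subseteq R_a\cap Y=0$ and $\nu(x,Z)=0$. By (5.2), $\mu(x,\cdot)$ acts by $1$ on $R_a$ and by $2$ on $R_{2a}$. Thus $\mu\in\mathcal L_{d_a,z_b}$.

Together with (6.1) and (6.3), this shows that outside a set of dimension at most $F(n)-n^2/5$, every law lies in a family $\mathcal C$ or, in the Lie case, in a family $\mathcal L$. The laws in the families $\mathcal L$ are not nilpotent. By Lemma 2.1(c), their closures contain the Lie families $\mathcal C$.

**Laws with an identity.** For these $\theta=1$ and $\delta\ge q\ge1$. If $\delta\ge2$, then $f(d_a,z_b)\le F(n-1)-(\delta-1)N(d_a)$. So (6.2) gives
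$$\dim\mathcal X_\tau\le F(n-1)-n^2/5.$$
If $\delta=1$, then $q=1$ and $t=0$. The algebra is then $k1\oplus R$ with $R^3=0$, so it lies in a family $\mathcal U$. Skeletons that are not large are covered by (6.1).

**Conclusion.** By Lemma 2.1, in each row of the table $M$ is the largest dimension of a family in the listed series. It is attained exactly at the stated indices. Moreover $M\ge F(n-1)$ in the two rows with identity, and $M\ge F(n)$ in the other rows.

Each variety is therefore the union of the closures of the families in its series and a set of dimension at most $M-n^2/5$. When two families tie, their closures are distinct, because the square of the radical of a general member has dimension $w$ in one and $w-1$ in the other. All three assertions follow. ∎

## 7. Hilbert schemes

In this section all laws are commutative.

**Lemma 7.1.** *For large $r$ and $d\ge r/2$, the nilpotent laws on $k^r$ with $\dim A/A^2=d$ and $A^3\ne0$ form a set of dimension less than $f(d,r-d)$.*

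*Proof.* Put $m=r-d$. For $t\ge r/1000$, use Corollary 3.4(c). For $1\le t<r/1000$, the flag $Z\subseteq A^2$ costs at most $dm+tr$ parameters. By Proposition 4.1, the dimension is then at most
$$dm+tr+N(d)(m-t)+22t^2r\le f(d,m)-t\bigl(N(d)-23tr\bigr).$$
Finally, $N(d)\ge r^2/8>23tr$. ∎

*Proof of Theorem 2.* We may assume $\eta\le1/10$. For $r\le n-1$, let $\mathcal M_r$ be the set of nilpotent laws on $k^r$ with $\dim A/A^2\le D$. Put
$$g(r)=\dim\mathcal M_r-r^2,\qquad d(r)=\min\{D,\lfloor2r/3\rfloor\}.$$

Suppose $r$ is large in terms of $\eta$. Then $(\frac12+\eta)r\le d(r)\le\frac23r$. So $f(d(r),r-d(r))\ge(\frac1{16}+c)r^3$ for some $c=c(\eta)>0$. Corollary 3.4(a), Lemma 7.1 and Lemma 2.1 give
$$\dim\mathcal M_r=f(d(r),r-d(r)).\tag{7.1}$$
They also show that the laws with $A^3=0$ and $\dim A/A^2=d(r)$ form an irreducible subset whose complement in $\mathcal M_r$ has smaller dimension.

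For any $r\le n-1$, consider pairs consisting of a law in $\mathcal M_r$ and a generating $D$-tuple. They form an open subset of $\mathcal M_r\times k^{rD}$ that projects onto $\mathcal M_r$. Adjoining an identity maps this set onto the set of subschemes of length $r+1$ supported at the origin. The fibres are free $\mathrm{GL}_r$-orbits. So these subschemes form a set of dimension $Dr+g(r)$.

Consequently, the subschemes of length $n$ with local lengths $r_1+1\ge r_2+1\ge\cdots$ form a set of dimension
$$Dn+\sum_ig(r_i).$$
Those supported at one point give $Dn+g(n-1)$. By (7.1) this is the asserted dimension, and it is attained by a single irreducible family, with the asserted Hilbert function.

It remains to show that $\sum_i g(r_i)<g(n-1)$ when the support has at least two points.

If $r_1\le0.9n$, then $\sum r_i^3\le0.81n^3$. Corollary 3.4 gives
$$\sum_i g(r_i)\le0.06\,n^3+O(n^{8/3}),$$
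whereas $g(n-1)\ge n^3/16-O(n^2)$.

If $r_1>0.9n$, put $j=n-1-r_1$, so that $1\le j<n/10$. Since $d(r_1)\ge0.45n$, formula (7.1) and Lemma 2.1(b) give, for large $n$,
$$g(n-1)-g(r_1)\ge j\left(\tfrac12d(r_1)^2-2n\right)\ge jn^2/10.$$
On the other hand,
$$\sum_{i>1}g(r_i)\le\sum_{i>1}r_i^3\le j^3\le jn^2/100.$$
This completes the proof. ∎
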